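\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\inner}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fg}{\mathfrak g}

\title[Isoperimetry on the classical groups]{Sharp Gaussian isoperimetry on the classical groups by variational comparison}
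\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the isoperimetric profile of $SO(N)$, $SU(N)$ and $Sp(N/2)$ to leading order at all volumes $v\le1/2$ with $\log(1/v)=o(N^2)$. It is the Gaussian profile multiplied by the square root of the spectral gap. This gives the optimal exponent in the Gromov--Milman concentration inequality, which is twice the classical one. We also raise the asymptotic lower bound for the logarithmic Sobolev constant from $1/2$ to $17/20$ of the gap, and show that for the unitary groups it is at most $14/15$ of the gap. The proofs adapt the variational comparison method that Yao~\cite{Yao1} used for free groups.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:introduction}

Let $G\subset U(N)$ be one of the groups $SO(N)$, $SU(N)$ and $Sp(N/2)$, where $N\ge5$, and $N$ is even in the last case. We give $G$ its Haar probability measure $\mu$ and the bi-invariant metric $\inner{X,Y}=\Re\Tr(X^*Y)$. The spectral gap $\lambda$ and the Ricci curvature $\kappa$ are
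\[
\begin{array}{c|ccc}
 &SO(N)&SU(N)&Sp(N/2)\\\hline
 \lambda&(N-1)/2&N-1/N&(N+1)/2\\
 \kappa&(N-2)/4&N/2&(N+2)/4
\end{array}
\]
so that $\lambda\sim2\kappa$ as $N\to\infty$. Write $\Per$ for the perimeter relative to $\mu$, and $\varphi,\Phi$ for the standard Gaussian density and distribution function. The isoperimetric profiles of $G$ and of Gaussian space are
\[
 I_G(v)=\inf\{\Per(E):\mu(E)=v\},\qquad \cI(v)=\varphi(\Phi^{-1}(v)).
\]
Both are symmetric about $v=1/2$. Throughout, $C$ and $c$ are positive absolute constants whose values may change between occurrences. Our main result identifies $I_G$.

\begin{theorem}\label{thm:iso}
For $0<v\le1/2$,
\begin{equation}\label{eq:iso}
 I_G(v)^2\ge\Bigl(\lambda-C-\frac6N\log\frac1v\Bigr)\cI(v)^2 .
\end{equation}
The leading term is optimal: if $0<v_N\le1/2$ and $\log(1/v_N)=o(N^2)$, then
\begin{equation}\label{eq:iso-limit}
 I_G(v_N)\sim\sqrt\lambda\,\cI(v_N)\qquad(N\to\infty).
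\end{equation}
\end{theorem}

The diameter of $G$ has order $\sqrt N$. Below this scale we obtain the exact exponent of the concentration function
\[
 \alpha_G(t)=\sup\bigl\{\mu(\dist(\cdot,A)>t):\mu(A)\ge1/2\bigr\}.
\]

\begin{corollary}\label{cor:concentration}
For $t>0$,
\begin{equation}\label{eq:concentration}
 \alpha_G(t)\le\frac12\exp\Bigl(-\frac{t^2}2\Bigl(\lambda-C-\frac{3\lambda t^2}N\Bigr)\Bigr).
\end{equation}
If $t_N\sqrt N\to\infty$ and $t_N/\sqrt N\to0$, then $\log\alpha_G(t_N)\sim-\lambda t_N^2/2$.
\end{corollary}

Finally, let $\rho(G)$ be the largest $\rho$ for which the logarithmic Sobolev inequality (LSI)
\begin{equation}\label{eq:LSI}
 \rho\Ent_\mu(x^2)\le2\int|\nabla x|^2\dd\mu,\qquad x\in C^\infty(G),
\end{equation}
holds, where $\Ent_\mu(y)=\int y\log y\dd\mu-\int y\dd\mu\,\log\int y\dd\mu$. It is classical that $\kappa\le\rho(G)\le\lambda$. For the unitary groups, neither bound is asymptotically sharp.

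\begin{theorem}\label{thm:LSI}
We have $\rho(G)\ge\frac{17}{20}\lambda-C$ and $\rho(U(N))\ge\frac{17}{20}N-C$. For both $SU(N)$ and $U(N)$, the constant $\rho$ is at most $(\frac{14}{15}+o(1))N$.
\end{theorem}

The standard estimates on $G$ come from Ricci curvature. They are the concentration inequality of Gromov and Milman~\cite{GM}, with exponent $\kappa t^2/2$, the bound $I_G\ge\sqrt\kappa\,\cI$ of Bakry and Ledoux~\cite{BL}, and the bound $\rho\ge\kappa$ of Bakry and \'Emery~\cite{BE}; see \cite{AS,Mec} for accounts and applications. The L\'evy--Gromov inequality gains only a factor $1+o(1)$ in the range of \eqref{eq:iso-limit}. The same is true of the refinements of the LSI in~\cite{Rot3}; see also~\cite{SC}. Comparisons with Gaussian space were obtained by Shioya and Takatsu~\cite{ST} for Stiefel manifolds with few columns, and by Ellis, Kindler, Lifshitz and Minzer~\cite{EKLM} for hypercontractive estimates on $G$, up to absolute constants. To our knowledge, it was open whether $\kappa$, $\lambda$ or an intermediate quantity governs isoperimetry and concentration on $G$. Theorem~\ref{thm:iso} and Corollary~\ref{cor:concentration} settle this in the stated ranges. Theorem~\ref{thm:LSI} does not determine the limit of $\rho(G)/\lambda$, which we leave open.

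We follow the \textbf{variational comparison method} of Yao~\cite{Yao1}, who used it for the LSI on free groups; a semigroup form is given in~\cite{Yao2}. In that method, failure of an inequality produces a solution of a Lagrange equation. Pairing the equation with a Laplacian then reduces the exclusion of this solution to a polynomial estimate. On manifolds, the variational step goes back to Rothaus~\cite{Rot1,Rot2} for the LSI and to Bavard and Pansu~\cite{BP} for isoperimetry. If \eqref{eq:LSI} fails, there is a nonconstant $f$ with
\[
 \Delta f+\tfrac12|\nabla f|^2+\rho f=\text{const}.
\]
Put $V=\nabla f$ and $H=\nabla^2f$. Pairing with the Laplacian of the measure $e^f\mu$ gives
\begin{equation}\label{eq:intro-pairing}
 \int\bigl(\kappa|V|^2+|H|^2\bigr)e^f\dd\mu=\rho\int|V|^2e^f\dd\mu .
\end{equation}
Failure of \eqref{eq:iso} gives a similar relation on a hypersurface of constant mean curvature, with the second fundamental form in place of $H$. The curvature bounds use nothing about $H$ except its trace.

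The comparison step shows that $|H|^2$ contributes as much as the curvature does. We use two polynomials $\cW(H,V)$ and $\cQ(H,V)$ whose integrals are known:
\[
 \int\cW\,e^f\dd\mu=\kappa^2\int|V|^2e^f\dd\mu,\qquad \int\cQ\,e^f\dd\mu=0 .
\]
The first identity is a weighted form of Matsushima's formula~\cite{Mat}; see also~\cite{MSY}. The second comes from the invariant quartic $\Tr V^4$. The main terms of both depend on $H$ through a \textbf{partial trace}, which is an $N\times N$ matrix. In the combination $2\cW-\cQ$, the terms coupling this matrix to $V$ cancel, and what remains is bounded by $\lambda|H|^2$ up to small errors. This yields Theorem~\ref{thm:iso}. Another combination yields Theorem~\ref{thm:LSI}.

Section~\ref{sec:preliminaries} collects the known results that we need. Section~\ref{sec:framework} proves the two variational criteria and the integral identities on general manifolds. Section~\ref{sec:groups} specializes to $G$ and deduces the main results from a quartic estimate, whose proof occupies Section~\ref{sec:quartic}.

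\section{Preliminaries}\label{sec:preliminaries}

In this section and the next, $M$ is a closed connected Riemannian manifold and $\mu$ is its normalized volume. Perimeters and the area measure $\mathrm dA$ on hypersurfaces are divided by the same normalizing constant.

\subsection*{Curvature and symmetric tensors}
Our convention is $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$. Symmetric $2$-tensors are identified with symmetric endomorphisms and carry the Hilbert--Schmidt inner product. For such tensors $H,K$, a tangent vector $V$ and an orthonormal basis $(e_a)$, put
\[
 \cR(H,K)=\sum_{a,b,c,d}H_{ab}K_{cd}\inner{R(e_a,e_c)e_d,e_b},\qquad
 |RV|^2=\sum_{a,b}|R(e_a,e_b)V|^2 .
\]
We write $R_V$ for the Jacobi operator $X\mapsto R(X,V)V$.

If $\Ric\ge\kappa>0$ and $Y$ is $L$-Lipschitz, then \cite{BE,Led}
\begin{equation}\label{eq:GM}
 \mu\Bigl(\Bigl|Y-\int Y\dd\mu\Bigr|>\varepsilon\Bigr)\le2e^{-\kappa\varepsilon^2/2L^2}.
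\end{equation}

\subsection*{Isoperimetric regions}
A set $E$ with $0<\mu(E)<1$ is an isoperimetric region if it has the least perimeter among sets of its volume. After $E$ is changed on a null set, $\partial E$ is the union of a smooth embedded hypersurface $\Sigma$ and a closed set of Hausdorff dimension at most $\dim M-8$. Moreover, $\Per(E)=\int_\Sigma\mathrm dA>0$; see~\cite{Mor}. There are functions $\chi_k\in C_c^\infty(\Sigma)$ such that
\begin{equation}\label{eq:cutoff}
 0\le\chi_k\le1,\qquad \chi_k\to1\ \text{a.e.},\qquad \int_\Sigma|\nabla\chi_k|^2\dd A\to0;
\end{equation}
see \cite{SZ}, \cite[Lemma~3.1]{MR} and \cite{Bay}. Hence every smooth tangent field $Z$ on $\Sigma$ with $Z\in L_2$ and $\Div_\Sigma Z\in L_1$ satisfies
\begin{equation}\label{eq:stokes}
 \int_\Sigma\Div_\Sigma Z\dd A=-\lim_k\int_\Sigma\inner{Z,\nabla\chi_k}\dd A=0 .
\end{equation}
For a unit normal $\nu$, let $SX=\nabla_X\nu$ be the shape operator, extended by $S\nu=0$, and let $h=\tr S$. We denote the average over $\Sigma$ by $\Av_\Sigma$.

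When $\Ric\ge0$, the profile $I_M$ is concave~\cite{BP,Bay}, so $I_M(v)/v$ is nonincreasing. The coarea formula then gives, for Lipschitz $g\ge0$,
\begin{equation}\label{eq:cheeger}
 \frac{I_M(v)}v\int g\dd\mu\le\int|\nabla g|\dd\mu\qquad\text{whenever }\mu(g>0)\le v .
\end{equation}

\subsection*{Logarithmic Sobolev inequalities}
Define $\rho(M)$ as in \eqref{eq:LSI}. By Rothaus~\cite{Rot1,Rot2}, for every $\rho>0$ the functional
\begin{equation}\label{eq:rothaus}
 2\int|\nabla x|^2\dd\mu-\rho\int x^2\log x^2\dd\mu
\end{equation}
attains its infimum on the unit sphere of $L_2(\mu)$ at a smooth, strictly positive function. The circle of length $2\pi$ has $\rho=1$; see~\cite{Wei}.

\subsection*{Tilted unitary matrices}
Let $\phi$ be a real continuous function on the circle, and let $Z_N=\int_{U(N)}e^{N\Tr\phi(U)}\dd\mu$. Hiai and Petz~\cite{HP} proved that
\begin{equation}\label{eq:HP}
 \lim_{N\to\infty}\frac{\log Z_N}{N^2}
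 =\max_p\Bigl(\int\phi\dd p-\sum_{k\ge1}\frac{|\widehat p(k)|^2}k\Bigr),
\end{equation}
where $p$ ranges over probability measures on the circle. The maximizer is unique, and under $Z_N^{-1}e^{N\Tr\phi(U)}\mu$ the empirical eigenvalue distribution converges to it in probability.

\section{A variational framework on compact manifolds}\label{sec:framework}

The two criteria below are known in substance; compare \cite{BP,Bay} for the first and \cite{Rot1,Rot3} for the second. We prove them in the form needed later.

\begin{theorem}[Variational criterion for isoperimetry]\label{thm:var-iso}
Let $J$ be continuous on $[0,1]$ and $C^2$ on $(0,1)$, with $J(0)\le0$ and $J(1)\le0$. Suppose that $I_M\ge J$ fails. Then there is an isoperimetric region $E$, of volume $v\in(0,1)$, such that $0<\Per(E)<J(v)$ and $S\in L_2(\Sigma)$. For the outer normal,
\begin{equation}\label{eq:var-iso}
 h=J'(v),\qquad \Av_\Sigma\bigl(\Ric(\nu,\nu)+|S|^2\bigr)\le-J''(v)\Per(E).
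\end{equation}
\end{theorem}

\begin{proof}
Sets of bounded perimeter form a compact family in $L_1$, and perimeter is lower semicontinuous. Therefore $F(E)=\Per(E)-J(\mu(E))$ has a minimizer $E$. Its value is negative by assumption, so $J(v)>\Per(E)$ and $0<v<1$. Clearly $E$ is an isoperimetric region.

Given $\chi\in C_c^\infty(\Sigma)$, deform $E$ by moving each $p\in\Sigma$ to $\exp_p(s\chi(p)\nu(p))$. At $s=0$, the first two derivatives of the volume are $\int\chi\dd A$ and $\int h\chi^2\dd A$. Those of the perimeter are
\[
 \int h\chi\dd A,\qquad
 \int\Bigl(|\nabla\chi|^2+\bigl(h^2-|S|^2-\Ric(\nu,\nu)\bigr)\chi^2\Bigr)\dd A .
\]
The first derivative of $F$ vanishes for every $\chi$, which gives the Lagrange equation $h=J'(v)$. The terms in $h^2$ then cancel from the second derivative, and we obtain
\[
 \int\bigl(\Ric(\nu,\nu)+|S|^2\bigr)\chi^2\dd A\le\int|\nabla\chi|^2\dd A-J''(v)\Bigl(\int\chi\dd A\Bigr)^2 .
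\]
Insert the functions \eqref{eq:cutoff} and apply Fatou's lemma.
\end{proof}

For smooth $f$, put $V=\nabla f$ and $H=\nabla^2f$. The operator $L=\Delta+\inner{V,\nabla\,\cdot\,}$ satisfies $\int(Lf)g\,e^f\dd\mu=-\int\inner{V,\nabla g}e^f\dd\mu$ for smooth $g$. Integrating Bochner's formula against $e^f$ gives
\[
 \int(Lf)(\Delta f)\,e^f\dd\mu=\int\bigl(\Ric(V,V)+|H|^2+H(V,V)\bigr)e^f\dd\mu .
\]
Since $\inner{V,\nabla|V|^2}=2H(V,V)$, it follows that
\begin{align}
 \int(Lf)\bigl(\Delta f+\tfrac12|V|^2\bigr)e^f\dd\mu&=\int\bigl(\Ric(V,V)+|H|^2\bigr)e^f\dd\mu,\label{eq:bochner1}\\
 \int\bigl(\tr H+|V|^2\bigr)^2e^f\dd\mu&=\int\bigl(\Ric(V,V)+|H|^2-H(V,V)\bigr)e^f\dd\mu.\label{eq:bochner2}
\end{align}

\begin{theorem}[Variational criterion for the LSI]\label{thm:var-LSI}
If $\rho>\rho(M)$, there is a nonconstant smooth $f$ with
\[
 \int\bigl(\Ric(V,V)+|H|^2\bigr)e^f\dd\mu=\rho\int|V|^2e^f\dd\mu .
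\]
\end{theorem}

\begin{proof}
The minimum of \eqref{eq:rothaus} is negative, so the minimizer $x=e^{f/2}$ is not constant. Its Lagrange equation says that $\Delta x+\rho x\log x$ is a multiple of $x$. Equivalently, $\Delta f+\frac12|V|^2+\rho f$ is constant. Pair this function with $Lf$ in $L_2(e^f\mu)$ and use \eqref{eq:bochner1}.
\end{proof}

Now assume that $\nabla R=0$, and let $\Psi$ be a parallel symmetric $4$-tensor. For a symmetric tensor $H$ and a vector $V$ at the same point, define
\begin{equation}\label{eq:WQ}
 \begin{aligned}
 \cW(H,V)&=2\cR(H,H+V\otimes V),\\
 \cQ(H,V)&=\Psi(V,V,V,V)+3\sum_{a,b}H_{ab}\Psi(V,V,e_a,e_b).
 \end{aligned}
\end{equation}

\begin{lemma}[Integral identities]\label{lem:identities}
\textup{(i)} For smooth $f$, with $V=\nabla f$ and $H=\nabla^2f$,
\[
 \int\cW(H,V)e^f\dd\mu=\int|RV|^2e^f\dd\mu,\qquad \int\cQ(H,V)e^f\dd\mu=0 .
\]
\textup{(ii)} Let $\Sigma$ be as in Theorem~\ref{thm:var-iso}. Choose the sign of $\nu$ so that $h\le0$, and put $V=\sqrt{-h}\,\nu$. Then $\tr S+|V|^2=0$, and
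\[
 \Av_\Sigma\cW(S,V)=\Av_\Sigma\bigl(|R\nu|^2-2|R_\nu|^2-2\inner{R_\nu,S^2}\bigr),\qquad \Av_\Sigma\cQ(S,V)=0 .
\]
\end{lemma}

\begin{proof}
(i) Define vector fields $Z$ and $Y$ by
\[
 \inner{Z,X}=\sum_b\inner{R(X,e_b)V,\nabla_{e_b}V},\qquad \inner{Y,X}=\Psi(V,V,V,X).
\]
Compute at a point where $\nabla e_a=0$. Since $R$ is parallel,
\[
 \Div Z=\sum_{a,b}\inner{R(e_a,e_b)He_a,He_b}+\sum_{a,b}\inner{R(e_a,e_b)V,\nabla_{e_a}\nabla_{e_b}V}.
\]
The first sum is $-\cR(H,H)$. Antisymmetrizing in $a,b$ shows that the second is $\frac12|RV|^2$. Also $\inner{Z,V}=-\cR(H,V\otimes V)$. Thus
\[
 2\Div(e^fZ)=\bigl(|RV|^2-\cW\bigr)e^f .
\]
Since $\Psi$ is parallel, $\Div(e^fY)=\cQ\,e^f$. Integrate both formulas.

(ii) Let $(e_i)$ be an orthonormal frame of $T\Sigma$ whose intrinsic covariant derivatives vanish at a given point. There $\nabla_{e_i}e_j=-S_{ij}\nu$ and $[e_i,e_j]=0$. Define a tangent field $Z$ by
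\[
 \inner{Z,X}=\sum_j\inner{R(X,e_j)\nu,\nabla_{e_j}\nu},\qquad X\in T\Sigma .
\]
Differentiating the four arguments in order gives
\[
 \Div_\Sigma Z=h\,\cR(S,\nu\otimes\nu)-\inner{R_\nu,S^2}-\cR(S,S)+\frac12\sum_{i,j}|R(e_i,e_j)\nu|^2 .
\]
The last sum equals $|R\nu|^2-2|R_\nu|^2$, and $V\otimes V=-h\,\nu\otimes\nu$. Hence
\[
 2\Div_\Sigma Z=|R\nu|^2-2|R_\nu|^2-2\inner{R_\nu,S^2}-\cW(S,V).
\]
Next, let $Y$ be the tangential part of the vector dual to $\Psi(\nu,\nu,\nu,\cdot)$. Then
\[
 \Div_\Sigma Y=3\sum_{i,j}S_{ij}\Psi(\nu,\nu,e_i,e_j)-h\Psi(\nu,\nu,\nu,\nu),
\]
so $\cQ(S,V)=-h\Div_\Sigma Y$, with $h$ constant. Because $S\in L_2$, both fields lie in $L_2$ and have integrable divergence. The claims follow from \eqref{eq:stokes}.
\end{proof}

\section{The classical-group setting and reduction}\label{sec:groups}

We return to $G$. The bounds involving $C$ in Section~\ref{sec:introduction} are trivial for bounded $N$ once $C$ is large. We therefore assume that $N$ exceeds a suitable absolute constant.

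\subsection{The invariant tensors}
Identify the tangent spaces with the Lie algebra $\fg$ by left translation, and fix an orthonormal basis $(e_a)$ of $\fg$. Matrices carry the inner product $\inner{A,B}=\Re\Tr(A^*B)$ and its norm $|\cdot|$. Set $\ell=N$ for $SU(N)$, and $\ell=N/2$ for the other two groups. Then
\[
 \lambda=\ell+O(1),\qquad \kappa=\ell/2+O(1).
\]
For every complex $N\times N$ matrix $A$, the standard completeness relations read
\begin{equation}\label{eq:completeness}
 \sum_ae_aAe_a=-\frac\ell N\Tr(A)\mathbf1+\omega(A),\qquad
 \omega(A)=\begin{cases}
 \frac12A^T,&G=SO(N),\\
 \frac1NA,&G=SU(N),\\
 -\frac12A^\dagger,&G=Sp(N/2).
 \end{cases}
\end{equation}
Here $A^\dagger=\Omega A^T\Omega^{-1}$ for the standard symplectic matrix $\Omega$. In particular, $\sum_ae_a^2=-\lambda\mathbf1$ and $|\omega(A)|\le|A|$.

For left-invariant fields, $\nabla_XY=\frac12[X,Y]$, so every $\operatorname{Ad}$-invariant tensor is parallel. This applies to $R(X,Y)Z=-\frac14[[X,Y],Z]$. It also applies to the symmetric tensor $\Psi$ determined by
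\[
 \Psi(X,X,X,X)=\Tr X^4,
\]
which we use in \eqref{eq:WQ} from now on. Since $\sum_a\ad_{e_a}\ad_{e_a}^*=4\kappa$ and $\tr(\ad_V^*\ad_V)=4\kappa|V|^2$,
\begin{equation}\label{eq:RV}
 |RV|^2=\frac1{16}\sum_a\tr\bigl(\ad_{e_a}^*\ad_V^*\ad_V\ad_{e_a}\bigr)=\kappa^2|V|^2 .
\end{equation}
For a unit vector $\nu$, we have $\inner{R_\nu X,X}=\frac14|[X,\nu]|^2\le|X|^2$ and $\tr R_\nu=\kappa$. Therefore
\begin{equation}\label{eq:jacobi}
 |R_\nu|^2\le\kappa,\qquad \inner{R_\nu,S^2}\le|S|^2 .
\end{equation}

\subsection{Reduction to a polynomial inequality}
The following algebraic statement is proved in Section~\ref{sec:quartic}.

\begin{lemma}[Quartic estimate]\label{lem:quartic}
Let $H$ be a symmetric endomorphism of $\fg$, let $V\in\fg$, and put $D=\tr H+|V|^2$. If $D=0$, then
\begin{equation}\label{eq:quartic-a}
 (\ell+C)|H|^2\ge2\cW(H,V)-\cQ(H,V)-\frac3N|V|^4 .
\end{equation}
For arbitrary $D$,
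\begin{equation}\label{eq:quartic-b}
 (\ell+C)|H|^2\ge\frac75\cW(H,V)-\frac{23}{80}\cQ(H,V)+\frac{c|V|^4-CD^2}N .
\end{equation}
\end{lemma}

\begin{theorem}[The comparison]\label{thm:comparison}
There is an absolute constant $C_1>0$ with the following properties. Every $\Sigma\subset G$ as in Theorem~\ref{thm:var-iso} satisfies
\begin{equation}\label{eq:comp-iso}
 \Av_\Sigma\bigl(\kappa+|S|^2\bigr)\ge\lambda-C_1-\frac{3h^2}{\lambda N}.
\end{equation}
Every smooth $f$ on $G$ satisfies
\begin{equation}\label{eq:comp-LSI}
 \int\bigl(\kappa|\nabla f|^2+|\nabla^2f|^2\bigr)e^f\dd\mu\ge\Bigl(\frac{17}{20}\lambda-C_1\Bigr)\int|\nabla f|^2e^f\dd\mu .
\end{equation}
\end{theorem}

\begin{proof}
Apply \eqref{eq:quartic-a} with $H=S$ and $V=\sqrt{-h}\,\nu$, and average over $\Sigma$. By Lemma~\ref{lem:identities}(ii), \eqref{eq:RV} and \eqref{eq:jacobi},
\[
 (\ell+C+4)\Av_\Sigma|S|^2\ge2\kappa^2-4\kappa-\frac{3h^2}N .
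\]
The coefficient on the left is at least $\lambda$, and $2\kappa^2-4\kappa=\ell^2/2+O(\ell)$. Thus
\[
 \Av_\Sigma|S|^2\ge\frac\ell2-C-\frac{3h^2}{\lambda N},
\]
and adding $\kappa$ proves \eqref{eq:comp-iso}.

Next apply \eqref{eq:quartic-b} with $V=\nabla f$ and $H=\nabla^2f$, and integrate against $e^f\mu$. Lemma~\ref{lem:identities}(i) evaluates the first two terms, and \eqref{eq:bochner2} evaluates the integral of $D^2$. By Young's inequality, $C|H(V,V)|\le c|V|^4+C'|H|^2$ for an absolute constant $C'$. We are left with
\[
 (\ell+C)\int|H|^2e^f\dd\mu\ge\Bigl(\frac75\kappa^2-C\Bigr)\int|V|^2e^f\dd\mu .
\]
So $\int|H|^2e^f\dd\mu\ge(\frac7{20}\ell-C)\int|V|^2e^f\dd\mu$, which proves \eqref{eq:comp-LSI}.
\end{proof}

\subsection{Proofs of the main results}
The trace will supply the test functions that show optimality. Put
\[
 X(U)=\sqrt{\frac{2\lambda}N}\,\Re\Tr U,\qquad
 Y(U)=\frac{\Re\Tr U^2}N+\frac{2(\Im\Tr U)^2}{N^2}.
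\]
Let $\Lambda(s)=\log\int e^{sX}\dd\mu$ and $\mu_s=e^{sX-\Lambda(s)}\mu$.

\begin{lemma}[The tilted trace]\label{lem:trace}
We have $|\nabla X|^2=\lambda(1-Y)$ and $|Y|\le1$, and $Y$ is $6/\sqrt N$-Lipschitz. For fixed $\varepsilon>0$ and large $N$,
\begin{equation}\label{eq:Ytail}
 \mu(|Y|>\varepsilon)\le2e^{-c\varepsilon^2N^2}.
\end{equation}
If $s_N=o(N)$, then uniformly for $|s|\le s_N$,
\begin{equation}\label{eq:Lambda}
 \int|Y|\dd\mu_s=o(1),\qquad \Lambda(s)=(1+o(1))\frac{s^2}2 .
\end{equation}
\end{lemma}

\begin{proof}
The gradient of $\Re\Tr U$ is the traceless part of $(U^*-U)/2$. This gives the formula for $|\nabla X|^2$, and hence $Y\le1$. Clearly $Y\ge-1$. The Lipschitz bound holds because $|\Tr U|\le N$ and $U\mapsto\Tr U^k$ is $k\sqrt N$-Lipschitz.

We have $\Delta X=-\lambda X$, and Schur orthogonality gives $\int X^2\dd\mu=\lambda/\ell$. Thus $\int Y\dd\mu=1-\lambda/\ell\to0$, and \eqref{eq:Ytail} follows from \eqref{eq:GM}. Integration by parts gives
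\[
 \Lambda'(s)=s\int(1-Y)\dd\mu_s,
\]
so $0\le\Lambda(s)\le s^2$. By Cauchy--Schwarz, $\mu_s(|Y|>\varepsilon)\le e^{2s^2}\mu(|Y|>\varepsilon)^{1/2}$. This tends to zero uniformly for $|s|\le s_N$, and both parts of \eqref{eq:Lambda} follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
Let $z>0$ be such that $\gamma=\lambda-C_1-3z^2/N$ is positive. We claim that
\begin{equation}\label{eq:claim}
 I_G\ge J,\qquad\text{where }J=\sqrt\gamma\,\bigl(\cI-\varphi(z)\bigr).
\end{equation}
Suppose not, and take $E$ and $v$ from Theorem~\ref{thm:var-iso}. Since $J(v)>0$, we have $|\Phi^{-1}(v)|<z$. Recall that $\cI'=-\Phi^{-1}$ and $\cI\,\cI''=-1$. The Lagrange equation therefore gives $h^2=\gamma\,\Phi^{-1}(v)^2\le\lambda z^2$. Combining \eqref{eq:comp-iso} with \eqref{eq:var-iso},
\[
 \gamma\le\Av_\Sigma\bigl(\kappa+|S|^2\bigr)\le-J''(v)\Per(E)<-J''(v)J(v)<\gamma .
\]
This contradiction proves \eqref{eq:claim}.

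Given $v\in(0,1)$, choose $z^2=\Phi^{-1}(v)^2+2N$, so that $\varphi(z)=e^{-N}\cI(v)$. We obtain
\begin{equation}\label{eq:iso-precise}
 I_G(v)^2\ge\Bigl(\lambda-C-\frac3N\Phi^{-1}(v)^2\Bigr)\cI(v)^2,
\end{equation}
which is trivial if the corresponding $\gamma$ is not positive. For $v\le1/2$ we have $\Phi^{-1}(v)^2\le2\log(1/v)$. This proves \eqref{eq:iso} and the lower bound in \eqref{eq:iso-limit}.

For the upper bound, we may pass to a subsequence and assume that $v_N\to v\in[0,1/2]$. Suppose first that $v>0$. By \eqref{eq:Lambda}, $X$ converges in law to a standard Gaussian variable, and $Y\to0$ in $L_1(\mu)$. Fix $t>-\Phi^{-1}(v)$ and $\varepsilon>0$. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,t]$ and $\chi=1$ on $[t+\varepsilon,\infty)$. For large $N$, \eqref{eq:cheeger} applies to $g=\chi(X)$ and gives
\[
 \limsup_{N\to\infty}\frac{I_G(v_N)}{\sqrt\lambda\,v_N}\le\frac{\int_{\mathbb R}\chi'\varphi}{\int_{\mathbb R}\chi\varphi}.
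\]
As $\varepsilon\downarrow0$ and $t\downarrow-\Phi^{-1}(v)$, the right-hand side tends to $\cI(v)/v$.

Now suppose that $v=0$, and put $z=\sqrt{2\log(1/v_N)}$. Then $z\to\infty$, $z=o(N)$ and $\cI(v_N)/v_N\sim z$. Fix $\varepsilon>0$, and set $t=(1+\varepsilon)z$ and $s=(1+2\varepsilon)z$. Markov's inequality and \eqref{eq:Lambda} give, for large $N$,
\begin{align*}
 \mu(X>t)&\le e^{\Lambda(t)-t^2}\le v_N,\\
 \mu_s(X\le t+1)&\le e^{(s-t)(t+1)+\Lambda(t)-\Lambda(s)}=e^{-\varepsilon^2z^2/2+o(z^2)} .
\end{align*}
Take $g=(e^{sX}-e^{st})_+$. On $\{X>t+1\}$ we have $g\ge(1-e^{-s})e^{sX}$, so $\int g\dd\mu\ge(1-o(1))e^{\Lambda(s)}$. On the other hand,
\[
 \int|\nabla g|\dd\mu\le s\sqrt\lambda\,e^{\Lambda(s)}\int\sqrt{1-Y}\dd\mu_s=(1+o(1))\,s\sqrt\lambda\,e^{\Lambda(s)} .
\]
By \eqref{eq:cheeger}, $I_G(v_N)/v_N\le(1+2\varepsilon+o(1))\sqrt\lambda\,z$. Let $\varepsilon\downarrow0$.
\end{proof}

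\begin{proof}[Proof of Corollary~\ref{cor:concentration}]
Let $\mu(A)\ge1/2$ and put $m(s)=\mu(\dist(\cdot,A)>s)$. We may assume that $m(t)>0$ and that $\gamma=\lambda-C-3\lambda t^2/N$ is positive, with $C$ as in \eqref{eq:iso-precise}. The function $z(s)=-\Phi^{-1}(m(s))$ is finite, nonnegative and nondecreasing on $[0,t]$. The coarea formula gives $-m'\ge I_G(m)$ almost everywhere, so $z'\ge I_G(m)/\cI(m)$ almost everywhere.

If $z(t)\le\sqrt\lambda\,t$, then \eqref{eq:iso-precise} gives $z'\ge\sqrt\gamma$ almost everywhere on $[0,t]$. Hence $z(t)\ge\sqrt\gamma\,t$ in all cases. Now \eqref{eq:concentration} follows from $\Phi(-z)\le\frac12e^{-z^2/2}$.

For the matching lower bound, take $A=\{X\le1\}$, which has measure at least $1/2$ for large $N$. Fix $\varepsilon>0$. Suppose that $|Y(U)|\le\varepsilon$ and $\dist(U,A)\le t_N$. For large $N$, we have $|Y|\le2\varepsilon$ along a shortest geodesic from $U$ to $A$, because $t_N=o(\sqrt N)$. Thus $X(U)\le r_N$, where $r_N=1+\sqrt{(1+2\varepsilon)\lambda}\,t_N$. It follows that
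\[
 \alpha_G(t_N)\ge\mu(X>r_N)-\mu(|Y|>\varepsilon).
\]
Here $r_N\to\infty$ and $r_N=o(N)$. By \eqref{eq:Lambda} and the G\"artner--Ellis theorem~\cite{DZ}, applied to $X/r_N$ at speed $r_N^2$, we have $\log\mu(X>r_N)\sim-r_N^2/2$. The second term is negligible by \eqref{eq:Ytail}. Let $\varepsilon\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:LSI}]
Theorem~\ref{thm:var-LSI} and \eqref{eq:comp-LSI} show that every $\rho>\rho(G)$ is at least $\frac{17}{20}\lambda-C_1$. This proves the first bound.

To pass to $U(N)$, we use the usual chain rule for entropy; compare~\cite{MM}. Let $x>0$ be smooth on $U(N)$, and define $y$ on the circle by
\[
 y(\det U)^2=\int_{SU(N)}x(Ug)^2\dd g .
\]
Then $\Ent_\mu(x^2)$ equals $\Ent(y^2)$ plus the average entropy of $x^2$ on the cosets of $SU(N)$. Let $\partial$ be differentiation along the unit vector $i\mathbf1/\sqrt N$, which is orthogonal to these cosets. It rotates $\det U$ at speed $\sqrt N$, so Cauchy--Schwarz gives $N\int|y'|^2\le\int|\partial x|^2\dd\mu$. Applying the LSI on the circle and on each coset yields
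\begin{equation}\label{eq:unitary}
 \rho(U(N))\ge\min\{\rho(SU(N)),N\}.
\end{equation}
This proves the second bound.

For the upper bound, we test the LSI on class functions, as in the passage to the free LSI in~\cite{HPU}. Put $a=2/5$, $b=-1/10$ and $\phi(\theta)=2a\cos\theta+b\cos2\theta$. The function
\[
 p(\theta)=1+2a\cos\theta+2b\cos2\theta=\tfrac25(3-\cos\theta)(1+\cos\theta)
\]
is a probability density with respect to $\mathrm d\theta/2\pi$. Completing squares shows that it is the maximizer in \eqref{eq:HP}, with value $a^2+b^2/2$. Let $x^2=Z_N^{-1}e^{N\Tr\phi(U)}$. Since $|\nabla\Tr\phi(U)|^2=\Tr\phi'(U)^2$, we get
\begin{align*}
 N^{-2}\Ent_\mu(x^2)&\longrightarrow\int\phi\,p\,\frac{\mathrm d\theta}{2\pi}-\Bigl(a^2+\frac{b^2}2\Bigr)=a^2+\frac{b^2}2=\frac{165}{1000},\\
 2N^{-3}\int|\nabla x|^2\dd\mu&\longrightarrow\frac12\int(\phi')^2p\,\frac{\mathrm d\theta}{2\pi}=a^2+b^2+a^2b=\frac{154}{1000}.
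\end{align*}
Hence $\rho(U(N))\le(\frac{14}{15}+o(1))N$. By \eqref{eq:unitary}, the same bound holds for $SU(N)$.
\end{proof}

\begin{remark}[Limits of Theorem~\ref{thm:iso}]
An inequality $I_G\ge\sqrt\gamma\,\cI$ at all volumes implies $\rho(G)\ge\gamma$; see~\cite{BL,Led}. By Theorem~\ref{thm:LSI}, the term $N^{-1}\log(1/v)$ therefore cannot be removed from \eqref{eq:iso} for $SU(N)$. The theorem also does not extend to $U(N)$, whose spectral gap is $N$. There the set $\{\Re\det U>0\}$ has volume $1/2$ and perimeter $\sqrt N/\pi$, which is less than $\sqrt N\,\cI(1/2)=\sqrt{N/2\pi}$.
\end{remark}

\section{The partial trace bound and quartic estimate}\label{sec:quartic}

It remains to prove Lemma~\ref{lem:quartic}. For symmetric endomorphisms $H,K$ of $\fg$, define
\[
 P(H)=-\sum_{a,b}H_{ab}e_ae_b,\qquad
 \sigma(H,K)=\sum_{a,b,c,d}H_{ab}K_{cd}\Tr(e_ae_ce_be_d).
\]
The partial trace $P(H)$ is a Hermitian matrix with $\Tr P(H)=\tr H$, and $\sigma(H,K)$ is real. The tensor $\widehat H=\sum H_{ab}e_a\otimes e_b$ has Hilbert--Schmidt norm $|H|$. In matrix entries, $\sigma(H,K)=\sum\widehat H_{ij,kl}\widehat K_{jk,li}$. Hence
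\begin{equation}\label{eq:sigma}
 |\sigma(H,K)|\le|H|\,|K| .
\end{equation}

Fix $H$ and $V$, and write
\[
 P=P(H),\qquad B=-V^2=P(V\otimes V),\qquad t=\tr H,\qquad \sigma_V=\sigma(H,V\otimes V).
\]
Let $P_0$ and $B_0$ be the traceless parts of $P$ and $B$. Since $\Tr B=|V|^2$,
\[
 |P|^2=|P_0|^2+\frac{t^2}N,\qquad
 \inner{P,B}=\inner{P_0,B_0}+\frac{t|V|^2}N,\qquad
 |B|^2=|B_0|^2+\frac{|V|^4}N .
\]

\begin{lemma}[Matrix form of the two polynomials]\label{lem:matrix}
With $D=t+|V|^2$,
\begin{align*}
 \cW(H,V)&=|P_0|^2+\inner{P_0,B_0}+\frac{tD}N-\sigma_V-\sigma(H,H),\\
 \cQ(H,V)&=|B_0|^2+2\inner{P_0,B_0}+\frac{|V|^4+2t|V|^2}N+\sigma_V .
\end{align*}
\end{lemma}

\begin{proof}
We have $\inner{R(e_a,e_c)e_d,e_b}=-\frac14\Tr([e_a,e_c][e_b,e_d])$. Expand the commutators and use the symmetry of $H$ and $K$ to get
\[
 2\cR(H,K)=\inner{P(H),P(K)}-\sigma(H,K).
\]
Taking $K=H+V\otimes V$ gives the first formula. Polarizing $\Tr X^4$ gives
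\[
 3\Psi(V,V,e_a,e_b)=\Tr(V^2e_ae_b)+\Tr(V^2e_be_a)+\Tr(e_aVe_bV).
\]
Thus $\cQ=|B|^2+2\inner{P,B}+\sigma_V$, which is the second formula.
\end{proof}

\begin{lemma}[The partial trace bound]\label{lem:partial}
For real $\theta$ with $|\theta|\le2$,
\begin{equation}\label{eq:partial}
 (\ell+C)|H|^2\ge2|P_0|^2+\frac{t^2}N+2\theta\sigma_V-\theta^2\frac{|V|^4}N-\frac CN|B|^2 .
\end{equation}
\end{lemma}

\begin{proof}
For a Hermitian matrix $A$, put
\[
 T_a=\tfrac12(Ae_a+e_aA)-\theta Ve_aV .
\]
Then $\sum_a\inner{He_a,T_a}=\inner{P,A}+\theta\sigma_V$. Expanding $\sum_a|\ell He_a-T_a|^2\ge0$ gives
\begin{equation}\label{eq:duality}
 \ell|H|^2\ge2\inner{P,A}+2\theta\sigma_V-\frac1\ell\sum_a|T_a|^2 .
\end{equation}
We evaluate the last sum by \eqref{eq:completeness}. Using $\Tr V=0$ in the third line,
\begin{align*}
 \sum_a\bigl|\tfrac12(Ae_a+e_aA)\bigr|^2&=\frac\lambda2|A|^2+\frac\ell{2N}(\Tr A)^2-\frac12\Tr(A\,\omega(A)),\\
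 \sum_a|Ve_aV|^2&=\frac\ell N|V|^4-\Tr(B\,\omega(B)),\\
 \sum_a\inner{Ae_a+e_aA,Ve_aV}&=-2\Re\Tr(\omega(AV)V).
\end{align*}
Recall that $V^T=-V$ in the orthogonal case and $V^\dagger=-V$ in the symplectic case. For the three groups, $\omega(AV)V$ is therefore $-\frac12VA^TV$, $\frac1NAV^2$ and $\frac12VA^\dagger V$, respectively. In each case its trace has modulus at most $|A|\,|B|$. Consequently,
\[
 \frac1\ell\sum_a|T_a|^2\le\frac12|A|^2+\frac{(\Tr A)^2}{2N}+\theta^2\frac{|V|^4}N+\frac CN\bigl(|A|^2+\theta^2|B|^2\bigr).
\]
Now choose $A=2P_0+\frac tN\mathbf1$. Then $\Tr A=t$ and $|A|\le2|P|$, and \eqref{eq:duality} becomes
\[
 \ell|H|^2\ge2|P_0|^2+\frac{t^2}N+2\theta\sigma_V-\theta^2\frac{|V|^4}N-\frac CN\bigl(|P|^2+\theta^2|B|^2\bigr).
\]
For large $N$, the case $\theta=0$ shows that $|P|^2\le2\ell|H|^2$. Using this in the error term proves \eqref{eq:partial}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:quartic}]
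Let $0\le\alpha,\beta\le2$, and apply Lemma~\ref{lem:partial} with $\theta=-(\alpha+\beta)/2$. Add $\beta\cQ-\alpha\cW$ to both sides, using Lemma~\ref{lem:matrix} on the right. The choice of $\theta$ removes $\sigma_V$. By \eqref{eq:sigma}, the term $\alpha\sigma(H,H)$ can be absorbed into $C|H|^2$. After substituting $t=D-|V|^2$, we find
\begin{equation}\label{eq:master}
 \begin{aligned}
 (\ell+C)|H|^2-\alpha\cW+\beta\cQ
 &\ge(2-\alpha)|P_0|^2+(2\beta-\alpha)\inner{P_0,B_0}+\beta|B_0|^2\\
 &\quad+\Bigl(1-\beta-\frac{(\alpha+\beta)^2}4\Bigr)\frac{|V|^4}N\\
 &\quad+\frac{(\alpha+2\beta-2)D|V|^2+(1-\alpha)D^2}N\\
 &\quad-\frac CN\Bigl(|B_0|^2+\frac{|V|^4}N\Bigr).
 \end{aligned}
\end{equation}

Take first $\alpha=2$, $\beta=1$ and $D=0$. All terms containing $P_0$ vanish, and the right-hand side of \eqref{eq:master} equals
\[
 \Bigl(1-\frac CN\Bigr)|B_0|^2-\Bigl(\frac94+\frac CN\Bigr)\frac{|V|^4}N .
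\]
For large $N$ this is at least $-3|V|^4/N$, which proves \eqref{eq:quartic-a}.

Next take $\alpha=7/5$ and $\beta=23/80$. The first line on the right of \eqref{eq:master} is
\[
 \frac35|P_0|^2-\frac{33}{40}\inner{P_0,B_0}+\frac{23}{80}|B_0|^2 .
\]
This form is positive definite, because
\[
 \Bigl(\frac{33}{40}\Bigr)^2=\frac{1089}{1600}<\frac{1104}{1600}=4\cdot\frac35\cdot\frac{23}{80}.
\]
It is therefore at least $c|B_0|^2$. The coefficient in the second line is
\[
 \frac{57}{80}-\frac{729}{1024}=\frac3{5120}.
\]
By Young's inequality, the third line is at least $-|V|^4/(5120N)-CD^2/N$. For large $N$, the fourth line is at least $-c|B_0|^2-|V|^4/(5120N)$. Adding these four bounds gives \eqref{eq:quartic-b}.
\end{proof}

\end{document}
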